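# Energy Conservation and Weak–Strong Uniqueness for a Hot Plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hot, collisionless plasma is described by the relativistic Vlasov–Maxwell system. DiPerna and Lions constructed global weak solutions and left open whether these conserve energy. We prove that in three dimensions every weak solution with bounded particle densities and bounded energy satisfies the energy balance, locally and at every time. No further moment, regularity or symmetry is assumed, and several species and an external current are allowed. As a consequence, for compactly supported initial densities, a solution with a Lipschitz field is the only weak solution with its data. The proof rests on a space-time estimate which shows that the work done by the field on the particles is an absolutely convergent series over dyadic frequencies and momenta.

## 1 Introduction

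In a hot plasma collisions are rare, and the particles interact only through the field which they generate together. For $N$ species and an external current $u$, the model is the relativistic Vlasov–Maxwell system

$$\partial_tf^\alpha+\hat v_\alpha\cdot\partial_xf^\alpha+e_\alpha(E+\hat v_\alpha\times H)\cdot\partial_vf^\alpha=0,\tag{VM.1}$$
$$\partial_tE-\operatorname{curl}H=-j-u,\qquad \partial_tH+\operatorname{curl}E=0,\tag{VM.2}$$
$$\operatorname{div}E=\rho,\qquad\operatorname{div}H=0.\tag{VM.3}$$

Here $f^\alpha(t,x,v)\ge0$ is the density of the species with charge $e_\alpha$ and rest mass $m_\alpha\ge1$, at position $x\in\mathbb R^3$ and momentum $v\in\mathbb R^3$. Furthermore,

$$v^0_\alpha=\sqrt{m_\alpha^2+|v|^2},\qquad \hat v_\alpha=\frac v{v^0_\alpha},\qquad(\rho,j)=\sum_\alpha e_\alpha\int(1,\hat v_\alpha)f^\alpha\,dv .$$

The units are such that neither the speed of light nor $4\pi$ appears. The current $u$ is given and divergence free. With $F=(E,H)$, the energy density and the energy flux are

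$$\mathfrak e=\sum_\alpha\int v^0_\alpha f^\alpha\,dv+\tfrac12|F|^2,\qquad \mathfrak s=\sum_\alpha\int vf^\alpha\,dv+E\times H .$$

Smooth solutions satisfy

$$\partial_t\mathfrak e+\operatorname{div}\mathfrak s=-E\cdot u.\tag{1.1}$$

Weber [We1] studied the optimal control of such a plasma by means of $u$ and met two obstacles. An energy estimate was not known for general weak solutions, so it had to be imposed as a constraint. Also, the control was not known to determine the weak solution. Both questions already arise for the Cauchy problem on $\mathbb R^3$, where the first goes back to [DL, Remark 4, p. 740].

In this paper we prove (1.1) for every weak solution with bounded $f^\alpha$ and locally bounded energy, on any open subset of space-time. On the whole space this gives conservation of energy and weak–strong uniqueness. Neither an energy inequality nor a renormalization property is required of the weak solution.

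The paper is arranged as follows. Section 2 contains the solution concept and the main results. Section 3 states the key estimate, Theorem 3.1. It is proved by an iteration in which we correct the momentum variable (Section 4), show that the particles disperse (Section 5), and estimate the radiation which they emit (Section 6). Sections 7 and 8 deduce the energy balance and uniqueness. Section 9 returns to the control problem.

The main difficulty is that the a priori bounds give only $E\in L^2$ and $j\in L^{4/3}$, so that $E\cdot j$ has no meaning. Energy might therefore be lost at, or come in from, infinite frequency or momentum. We exclude this using two facts. A light wave mostly makes a particle oscillate, and this oscillation can be subtracted from the momentum. The force which remains is too weak to keep fast particles concentrated.

Weak solutions were constructed by DiPerna and Lions [DL]; see Rein [Re] for the relativistic system and Weber [We2] for containers and external currents. Energy conservation was proved under additional assumptions by Sospedra-Alfonso [So], who requires a $BV$ field and a square integrable momentum moment, and by Bardos, Besse and Nguyen [BBN], who require a square integrable kinetic energy density. In both cases $j\in L^2$. For the Vlasov–Poisson system, unconditional energy conservation was obtained recently by Wang [Wa] through compensated integrability. Global classical solutions for one species and large data are obtained in the preprint [OA], with uniqueness among classical solutions.

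Several of our tools come from elsewhere. The absence of resonance between particles and light was used in [GS, KS, BGP], and for $L^2$ vacuum fields in [JM]. The change of momentum is a normal form in the sense of Shatah [Sh], akin to the oscillation-center variables of plasma physics. The use of space-time Fourier norms and of the Coulomb gauge follows work on the Maxwell–Klein–Gordon system [KM, MS], and Lemma 5.4 is a kinetic counterpart of a cancellation found in [MS]. Lemma 5.1 uses an interaction functional as in [Bo, CKSTT]. The idea that particles which rarely turn cannot stay close to each other is also used, for classical solutions, in [OA]. The comparison of trajectories in Section 8 is in the spirit of Loeper [Lo].

## 2 Weak formulation and main results

We abbreviate $L^2_tL^\infty_x$ by $L^2L^\infty$, and likewise for other exponents.

**Definition 2.1.** (i) Let $\mathcal O\subset\mathbb R\times\mathbb R^3$ be open and $u\in L^2_{\rm loc}(\mathcal O)$. We call $((f^\alpha)_\alpha,F)$ a *local weak solution* on $\mathcal O$ if (VM) holds in the sense of distributions and, for every compact $\mathcal K\subset\mathcal O$,

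$$0\le f^\alpha\in L^\infty(\mathcal K\times\mathbb R^3),\qquad 1_{\mathcal K}\,\mathfrak e\in L^\infty L^1 .$$

(ii) Let $u\in L^2([0,T]\times\mathbb R^3)$. Let the data $0\le\mathring f^\alpha\in L^\infty$ and $\mathring F$ have finite energy and satisfy (VM.3). A *weak solution on $[0,T[$* is a distributional solution of the Cauchy problem on $[0,T[\times\mathbb R^3$ with $0\le f^\alpha\in L^\infty$ and $\mathfrak e\in L^\infty L^1$.

We always use the representatives which are weakly continuous in time. By lower semicontinuity they obey the above bounds at every time. Splitting the $v$-integral at a suitable radius gives

$$\int f^\alpha\,dv\lesssim\Big(\int v^0_\alpha f^\alpha\,dv\Big)^{3/4},\qquad\int\frac{f^\alpha}{v^0_\alpha}\,dv\lesssim\Big(\int v^0_\alpha f^\alpha\,dv\Big)^{1/2}.\tag{2.1}$$

Let $w(v)$ be smooth, radial, and constant for large $|v|$. Then for $\varphi\in C_c^\infty(\mathcal O)$,

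$$\Big[\iint\varphi wf^\alpha\,dv\,dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\iint\big(w(\partial_t+\hat v_\alpha\cdot\partial_x)\varphi+e_\alpha\varphi E\cdot\partial_vw\big)f^\alpha\,dv\,dx\,dt.\tag{2.2}$$

Indeed, cutting off $w$ at $|v|\sim R$ causes an error bounded by $C\iint|\varphi||E|\int_{|v|\ge R}f^\alpha/v_\alpha^0$, which tends to zero by (2.1). With $w=1$ we see that (VM.3) is propagated by (VM.1) and (VM.2).

We need the following special case of the existence theorem in [We2], namely that of a ball with an absorbing wall and constant material parameters.

**Proposition 2.2.** *For every ball $\Omega$ and all data as in Definition 2.1(ii), there is a distributional solution of (VM.1), (VM.2) on $]0,1[\times\Omega$ with $u=0$, $0\le f^\alpha\in L^\infty$ and $\mathfrak e\in L^\infty L^1$ which attains the data in $\Omega$.*

Our results are the following.

**Theorem 2.3.** *Every local weak solution satisfies (1.1). More precisely, for all $\varphi\in C_c^\infty(\mathcal O)$ and all $t_1<t_2$,*

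$$\Big[\int\varphi\,\mathfrak e\,dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(\mathfrak e\,\partial_t\varphi+\mathfrak s\cdot\partial_x\varphi-\varphi E\cdot u\big)\,dx\,dt .$$

**Theorem 2.4.** *Every weak solution on $[0,T[$ satisfies $F\in C([0,T[;L^2)$ and*

$$\int\mathfrak e(t)\,dx=\int\mathfrak e(0)\,dx-\int_0^t\!\!\int E\cdot u\,dx\,dt'\qquad\text{for all }t\in[0,T[.$$

**Theorem 2.5.** *Let the $\mathring f^\alpha$ have compact support. Suppose that some weak solution on $[0,T[$ has a field in $L^\infty_{\rm loc}([0,T[;W^{1,\infty}_{\rm loc}(\mathbb R^3))$. Then there is no other weak solution with the same data and the same $u$.*

By [OA, Theorem 1.1], the data in the next statement generate a global smooth solution of finite energy, with compact support in $(x,v)$ on bounded time intervals. Theorem 2.5 then gives the following. It is the only place where we use [OA].

**Corollary 2.6.** *Let $N=1$, $m_1=e_1=1$, $u=0$ and $0\le\mathring f\in C_c^\infty$. Let $\mathring F\in L^2$ be bounded together with all its derivatives and satisfy (VM.3). Then there is exactly one global weak solution, and it is smooth.*

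## 3 The key estimate

Until the end of the proof of Theorem 2.3 we fix a local weak solution on $\mathcal O$. A *cutoff* is a function $0\le\chi\in C_c^\infty(\mathcal O)$. Statements about $f$ refer to any one species. We drop the index $\alpha$, and in estimates also the factor $e_\alpha$. We write

$$K=E+\hat v\times H,\qquad\mathcal T=\partial_t+\hat v\cdot\partial_x,\qquad\mathcal L=\mathcal T+K\cdot\partial_v .$$

The Fourier variables of $(t,x)$ are $(\tau,\xi)$, and $m(D)$ is the multiplier with symbol $m$. The symbol of $\mathcal T$ is $i\sigma$, where $\sigma=\tau+\xi\cdot\hat v$. We denote by $\mathbb P$ the projection onto divergence free fields and by $\|\cdot\|_2$ the space-time $L^2$-norm. The *modulation* is $||\tau|-|\xi||$, and

$$\|G\|_{X^r}=\big\|\langle|\tau|-|\xi|\rangle^r\,\hat G\big\|_2 .$$

Let $\beta$ be smooth, even, nonincreasing on $[0,\infty[$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\beta_{\le r}=\beta(\cdot/r)$ and $\beta_r=\beta_{\le r}-\beta_{\le r/2}$. In every dyadic decomposition the lowest piece is understood to be $\beta_{\le r}$. Frequencies $\lambda,\mu\ge1$, momenta $R\ge1$ and angles $\theta,\phi\le1$ are dyadic, after rounding if necessary. We set

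$$P_\lambda=\beta_\lambda(|D_x|),\qquad\Phi_\mu(x)=\mu^3(1+\mu|x|)^{-10},\qquad(\rho_R,j_R)=\int\beta_R(|v|)(1,\hat v)f\,dv .$$

Implicit constants may depend on the solution and on the cutoffs. The sign $\lessapprox$ allows an additional factor $C_\iota(\lambda\mu R)^\iota$ for every $\iota>0$, formed from the frequencies and momenta present. The letter $c$ denotes small positive constants. Define

$$M(\lambda,R)=\lambda^{-1/2}\|P_\lambda(\chi\rho_R,\chi j_R)\|_2,\qquad I(\lambda,R)=\|\mathbb PP_\lambda(\chi j_R)\|_{X^{-1/2}} .$$

**Theorem 3.1.** *There is $c>0$ such that $M(\lambda,R)+I(\lambda,R)\lesssim(\lambda R)^{-c}$ for every cutoff $\chi$.*

### 3.1 Some estimates

The energy bound, (2.1) and Bernstein's inequality give

$$\|\chi\rho_R\|_{L^\infty L^1}\lesssim R^{-1},\qquad\|\chi\rho_R\|_{L^\infty L^2}\lesssim R,\qquad\|P_\lambda(\chi\rho,\chi j)\|_2\lesssim\lambda^{3/4}.\tag{3.1}$$

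If $G$ has spatial frequency $\lambda$, then on bounded time intervals

$$\|G\|_{L^2L^\infty}\lessapprox\lambda\|G\|_{X^{1/2}}.\tag{3.2}$$

For modulations above $\lambda$, this is Bernstein's inequality. The rest of $G$ is a superposition of modulated free waves whose data have total $L^2$-norm $\lessapprox\|G\|_{X^{1/2}}$. To these we apply the Strichartz estimate $\|e^{\pm it|D_x|}P_\lambda\|_{L^2\to L^rL^\infty}\lesssim\lambda^{3/2-1/r}$, valid for $r>2$ [GV]. The same representation gives $\|G\|_{L^\infty L^2}\lessapprox\|G\|_{X^{1/2}}$ if the modulation is $\lesssim\lambda$.

Testing (VM.1) with $\chi\psi$ gives

$$\Big|\iiint\chi f\,\mathcal T\psi\Big|\lesssim\iint_{\operatorname{supp}\chi}\int f\big(|\psi|+|F||\partial_v\psi|\big).\tag{3.3}$$

In duality arguments we take test functions with compact Fourier support in $(\tau,\xi)$, so that they are smooth.

**Lemma 3.2.** *For every $\iota>0$,*

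$$M\lesssim\min\{\lambda/R,\ R\lambda^{-1/2}\},\qquad I\lesssim\min\{\lambda^{1+\iota}/R,\ R^7\lambda^{-1/2}\}.$$

*If $R\ge2$, then also $\|P_\lambda(\chi\rho_R)\|_2\lesssim R^3\lambda^{-1/8}$.*

*Proof.* The bounds for $M$ and the first bound for $I$ follow from (3.1) and (3.2).

Let $G$ have frequency $\lambda\ge2$ and $\|G\|_{X^{1/2}}\le1$. Its part with modulation above $c\lambda R^{-2}$ has $L^2$-norm $\lesssim R\lambda^{-1/2}$ and is paired with $\chi j_R$ by (3.1). On the remaining part we have $|\sigma|\gtrsim\lambda R^{-2}$ for $|v|\le2R$. Hence there $\beta_R\hat v\cdot G=\mathcal T\psi$, with $\|\psi\|_2+\|\partial_v\psi\|_2\lesssim R^4/\lambda$ for each $v$. Now apply (3.3).

For the last claim let $\|G\|_2\le1$ and write $\beta_RG=\beta_R\beta(\sigma\lambda^{-3/4})G+\mathcal T\psi$. For fixed $(\tau,\xi)$ the first symbol lives on a $v$-set of measure $\lesssim R^3\lambda^{-1/4}$, so this term contributes $\lesssim R\lambda^{-1/8}$. For the second use (3.3) and $\|\psi\|_2+\|\partial_v\psi\|_2\lesssim\lambda^{-1/2}$. ∎

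Thus Theorem 3.1 only has to be proved for large $R$ in the range

$$\lambda^{1/20}\le R\le\lambda^2.\tag{3.4}$$

### 3.2 Localized fields and the induction hypothesis

Given a cutoff $\chi_1$, regard $\chi_1F$ as a two-form on $\mathbb R^4$, and let $F^\flat=(E^\flat,H^\flat)$ be its Euclidean $L^2$-projection onto closed forms. The homogeneous Maxwell equations give $d(\chi_1F)=d\chi_1\wedge F\in L^2$. Therefore

$$\chi_1F-F^\flat\in H^1(\mathbb R^4).$$

So $F^\flat$ solves Maxwell's equations on $\mathbb R^4$, with sources $(\rho^\flat,j^\flat)\in\chi_1(\rho,j)+L^2(\mathbb R^4)$ which obey the continuity equation. For $\mu\ge2$ introduce the potentials

$$A_\mu=\operatorname{curl}(-\Delta)^{-1}P_\mu H^\flat,\qquad U_\mu=(-\Delta)^{-1}P_\mu\rho^\flat .$$

Then $(\partial_t^2-\Delta)A_\mu=\mathbb PP_\mu j^\flat$, and

$$P_\mu(E^\flat+\hat v\times H^\flat)=-\mathcal TA_\mu+\partial_x(\hat v\cdot A_\mu-U_\mu),\tag{3.5}$$

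$$\big||\tau|-|\xi|\big|\,\big(|\widehat{\mathbb PE^\flat}|+|\widehat{H^\flat}|\big)=|\widehat{\mathbb Pj^\flat}|.\tag{3.6}$$

For $0\le s\le3/8$ consider the following hypothesis.

**(H$_s$)** For all cutoffs, all species and all $\iota>0$,
$$\sup_RM(\lambda,R)+\|\mathbb PP_\lambda(\chi j)\|_{X^{-1/2}}\lesssim\lambda^{s+\iota}.$$

It holds for $s=3/8$. Indeed, $M\lesssim\lambda^{1/4}$ by Lemma 3.2. Moreover, $\mathbb PP_\lambda(\chi j)$ is $O(1)$ in $X^{-1}$ by (3.6) and $O(\lambda^{3/4})$ in $X^0$ by (3.1).

Hypothesis (H$_s$) implies

$$\|P_\mu(\chi\rho,\chi j)\|_2+\|\Phi_\mu*(\chi\rho_R)\|_2\lessapprox\mu^{1/2+s},\qquad\|P_\mu(\mathbb PE^\flat,H^\flat)\|_{X^{1/2}}\lessapprox\mu^s.\tag{3.7}$$

For the first term, sum over $R$ using $M(\mu,R)\lesssim\mu/R$. For the second use $|\hat\Phi_\mu(\xi)|\lesssim\min\{1,\mu/|\xi|\}$, and for the third use (3.6).

## 4 A corrected momentum

In Sections 4–6 we assume (H$_s$), and all momenta $R$ are large. Fix $\chi$ and $R$, and put

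$$\Sigma=\{R/8\le|v|\le8R\},\qquad\varrho=1_{\operatorname{supp}\chi}\int_\Sigma f\,dv,\qquad g=R^{3/2}\varrho^{1/2}.$$

Then

$$\varrho\lesssim g\lesssim R^3,\qquad\|\varrho\|_{L^\infty L^1}\lesssim R^{-1},\qquad\|g\|_{L^\infty L^2}\lesssim R.\tag{4.1}$$

We write $\omega=v/|v|$ and $z^\perp=z-(z\cdot\omega)\omega$. The sine of the angle between $\xi$ and $v$ is $\vartheta=|\xi\times\omega|/|\xi|$.

### 4.1 Majorants

Let $R^{-1}\le\theta\le1$. The map $q(v)=(\log|v|,\omega/\theta)$ takes values in the cylinder $\mathbb R\times\theta^{-1}S^2\subset\mathbb R^4$, whose geometry is bounded uniformly in $\theta$. Derivatives on this cylinder are expressed by the vector fields $\mathcal D=(v\cdot\partial_v,\ \theta\,v\times\partial_v)$. For $|v|\sim R$ we have $dv\sim R^3\theta^2\,dq$.

For a function $\psi(t,x,v)$ define

$$\psi^\sharp(t,x)=\Big(\frac1{R^3\theta^2}\sum_{k\le3}\int_{R/32\le|v|\le32R}|\mathcal D^k\psi|^2\,dv\Big)^{1/2}.$$

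Let $\psi^*(t,x,v)$ be the supremum of $|\psi|+|\mathcal D\psi|$ over all $v'$ with $|q(v')-q(v)|\le1/2$.

We say that $h(v)$ is *$\theta$-dominated by* a number $h_0$ if

$$\|h\|_{L^\infty(\Sigma)}\lesssim h_0\qquad\text{and}\qquad\|h\|_{L^2(\Sigma)}\lesssim R^{3/2}\theta h_0.$$

Sobolev's inequality on unit balls of the cylinder shows that $\psi^*$ is $\theta$-dominated by $\psi^\sharp$. On $\operatorname{supp}\chi$, domination and the Cauchy–Schwarz inequality give

$$\int_\Sigma f|h|\,dv\lesssim\varrho_\theta h_0,\qquad\text{where }\varrho_\theta=\min\{\varrho,\theta g\}.\tag{4.2}$$

Let $S(\theta)$ be the class of symbols $m(\tau,\xi,v)$ which vanish for $\vartheta>2\theta$ and are bounded, together with all their $\mathcal D$-derivatives, for $|v|\sim R$. No regularity in $(\tau,\xi)$ is required. Membership is checked with the following bounds, valid for $\vartheta\le2\theta$ and $k\ge0$:

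$$|\mathcal D^k(\mathbb P(\xi)\hat v)|+|\xi|^{-1}|\mathcal D^k\xi^\perp|\lesssim\theta,\qquad|\mathcal D^k\vartheta^2|+|\xi|^{-1}|\mathcal D^{k+1}\sigma|\lesssim\theta^2.\tag{4.3}$$

These hold because $|v\times\partial_v(\xi\cdot\omega)|=|\xi|\vartheta$ and $(v\cdot\partial_v)^{k+1}|\hat v|=O(R^{-2})$.

**Lemma 4.1.** *Let $m\in S(\theta)$ and $\psi=m(D,v)G$. Then $\|\psi^\sharp\|_2\lesssim\|G\|_2$. If $G$ has frequency $\lambda$, then*

$$\|\psi^\sharp\|_{L^2L^\infty}\lessapprox\lambda\|G\|_{X^{1/2}}.$$

*If in addition its modulation is $\lesssim\lambda$, then $\|\psi^\sharp\|_{L^\infty L^6}\lessapprox\lambda\theta^{2/3}\|G\|_{X^{1/2}}$.*

*Proof.* By Minkowski's inequality we may take the $L^2_v$-norm last. For fixed $v$ apply Plancherel's theorem, (3.2), or Bernstein's inequality on a $\xi$-set of measure $\lesssim\lambda^3\theta^2$. Then integrate the squares in $v$. For fixed $\xi$, the symbol lives on a $v$-set of measure $\lesssim R^3\theta^2$. ∎

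### 4.2 Splitting the force

Choose $\chi_1=1$ near $\operatorname{supp}\chi$ in Section 3.2, and let $\phi_0=R^{-1/3}$. Let $Q_{\mu,\phi}$ have the symbol $\beta\big(64(|\tau|-|\xi|)/(\mu\phi^2)\big)$. Since $|\xi|-|\xi\cdot\hat v|\ge|\xi|\vartheta^2/2$, we have

$$|\sigma|\ge\mu\phi^2/32\qquad\text{on }\operatorname{supp}Q_{\mu,\phi}\cap\{|\xi|\ge\mu/2,\ \vartheta\ge\phi/2\}.\tag{4.4}$$

By (3.5), on $\operatorname{supp}\chi$ we can write $K=\mathcal Ty+k+b$, where

$$y=\sum_{\mu\ge2}\Big(-A_\mu+\sum_{\phi_0<\phi\le1}y_{\mu,\phi}\Big),\qquad y_{\mu,\phi}=\mathcal T^{-1}\beta_\phi(\vartheta)Q_{\mu,\phi}\,\partial_x(\hat v\cdot A_\mu),$$

$$k=\sum_{\mu\ge2}\beta_{\le\phi_0}(\vartheta)\,\partial_x(\hat v\cdot A_\mu),\qquad b=\sum_{\mu\ge1}b_\mu,$$

$$b_\mu=\partial_x\Big(\sum_{\phi_0<\phi\le1}\beta_\phi(\vartheta)(1-Q_{\mu,\phi})\,\hat v\cdot A_\mu-U_\mu\Big)+b_\mu^0\qquad(\mu\ge2).\tag{4.5}$$

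Here $b_\mu^0$ is the Lorentz force of $P_\mu(\chi_1F-F^\flat)$, a field of size $O(1/\mu)$ in $L^2$, and $b_1$ is the force of $P_1(\chi_1F)$. Thus $\mathcal Ty$ is the oscillatory force, $k$ comes from waves nearly parallel to the particle, and $b$ is the rest.

Put $\mathfrak b_\mu=\sup_\Sigma|b_\mu|$ and $\mathfrak b^\perp_\mu=\sup_\Sigma|b_\mu^\perp|$, and let $\mathfrak b,\mathfrak b^\perp$ be their sums over $\mu$. Finally, let

$$B=\iint\chi\int_\Sigma f|b|,\qquad B^\perp=\iint\chi\int_\Sigma f|b^\perp| .$$

**Lemma 4.2.** *We have*

$$\|\mathfrak b_\mu\|_2\lessapprox\mu^{s-1/2},\qquad\|\mathfrak b_\mu^\perp\|_2\lessapprox\mu^{-1}\big(1+\|P_\mu(\chi_1\rho,\chi_1j)\|_2\big),\qquad B\lessapprox R^{4s}.$$

*Moreover, $\mathfrak b_\mu\lesssim\Phi_\mu*\mathfrak b_\mu$, so that $\|\mathfrak b_\mu\|_{L^2L^\infty}\lesssim\mu^{3/2}\|\mathfrak b_\mu\|_2$. The same holds for $\mathfrak b_\mu^\perp$.*

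*Proof.* By (4.3), the $\phi$-term of (4.5) is a multiplier of class $\mu\phi\,S(\phi)$ applied to $(1-Q_{\mu,\phi})A_\mu$. Its $\perp$-part is of class $\mu\phi^2S(\phi)$. By (3.6) and (3.7),

$$\mu\|(1-Q_{\mu,\phi})A_\mu\|_2\lessapprox\min\big\{(\mu\phi^2)^{-1/2}\mu^s,\ (\mu\phi^2)^{-1}\|P_\mu j^\flat\|_2\big\}.$$

Also $\|\partial_xU_\mu\|_2\lesssim\mu^{-1}\|P_\mu\rho^\flat\|_2$. Lemma 4.1 now gives the first two bounds.

The convolution bound holds because $b_\mu$ has frequency $\mu$ for each $v$. Together with (3.1) and (3.7) it gives

$$B\lessapprox\sum_\mu\mu^{s-1/2}\min\{\mu^{1/2+s},R\}\lessapprox R^{4s}.\qquad∎$$

### 4.3 Removing the oscillation

From now on $R^{-2/3}\le\theta\le1$ and $\theta'=\min\{\theta,\phi_0\}$. We fix a small constant $c_0>0$.

**Lemma 4.3.** *There are a smooth map $p(t,x,v)$, defined for $v\in\Sigma$, and nonnegative functions $\mathcal F$ and $\mathcal A=\sum_\mu\mathcal A_\mu$ of $(t,x)$ with the following properties. First, $|q(p)-q(v)|\le4c_0$ and*

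$$\|\mathcal F\|_2\lesssim1,\qquad\|\mathcal A_\mu\|_{L^2L^\infty}\lessapprox\mu^s,\qquad\|\mathcal A_\mu\|_2\lessapprox\mu^{-1}.\tag{4.6}$$

*Second, on $\operatorname{supp}\chi$ and for every $h\ge0$ which is $\theta$-dominated by $1$,*

$$\int_\Sigma f\,|q(p)-q(v)|\,h\,dv\lesssim\frac{g\mathcal A}R,\tag{4.7}$$

$$\int_\Sigma f\,|\mathcal L[q(p)]|\,h\,dv\lesssim\frac{gW}R+\frac1{R\theta}\int_\Sigma f\big(|b^\perp|+\theta|b|\big)h\,dv,\tag{4.8}$$

*where $W=R^{-2/3}(\mathcal F+|F|\mathcal A)+|F|\,1_{\{\mathcal A\ge cR\theta'\}}$.*

*Proof.* Let $\Pi$ be the Fourier projection onto a ball in $(\tau,\xi)$. The function $\mathcal Ty$ is a finite sum of multipliers from the classes $S(\phi)$ applied to $F^\flat\in L^2$. By Lemma 4.1 we can take the ball so large that $\sup_\Sigma|(1-\Pi)\mathcal Ty|$ has $L^2$-norm at most $R^{-2/3}$. None of the bounds below depends on this choice.

The derivative of $q$ is $q'z=\big(\omega\cdot z/|v|,\ z^\perp/(\theta|v|)\big)$. Put

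$$a=q'\Pi y,\qquad Z(a)=\beta(|a|/c_0)\,a .$$

Let $q(p)$ be the point of the cylinder nearest to $q(v)-Z(a)$. Then $p$ is smooth, and $|q(p)-q(v)|\le\min\{4c_0,2|a|\}$. With $\tilde k=k+(1-\Pi)\mathcal Ty$ we have $\mathcal Ta=q'(K-\tilde k-b)$. Hence

$$\mathcal L[q(v)-Z(a)]=(1-Z'(a))\,q'K+Z'(a)\big(q'\tilde k+q'b-K\cdot\partial_va\big),$$

and therefore

$$|\mathcal L[q(p)]|\lesssim\frac{|F|}{R\theta}1_{\{|a|\ge c_0\}}+|q'\tilde k|+|q'b|+|F||\partial_va|.\tag{4.9}$$

By (4.3) and (4.4), both $\phi\,y_{\mu,\phi}$ and $y_{\mu,\phi}^\perp$ are $S(\phi)$-multipliers of $A_\mu$. We count $-A_\mu$ with the terms $\phi=1$. Let $\mathcal A_{\mu,\phi}$ be the majorant $(\phi\Pi y_{\mu,\phi},\Pi y_{\mu,\phi}^\perp)^\sharp$ at the scale $\phi$, and let $\mathcal A_\mu=\sum_\phi\mathcal A_{\mu,\phi}$. The bounds for $\mathcal A_\mu$ follow from Lemma 4.1 and (3.7).

Write $(a_0,a_1)\in\mathbb R\times\mathbb R^3$ for the $(\mu,\phi)$-term of $a$. The functions

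$$R\phi\,\big(|a_0|+R\phi|\partial_va_0|\big)\qquad\text{and}\qquad R\theta\,\big(|a_1|+R\phi|\partial_va_1|\big)$$

are $\phi$-dominated by $\mathcal A_{\mu,\phi}$. In particular $|a|\lesssim\mathcal A/(R\theta')$. When integrating against $fh$, we apply (4.2) to $a_0$ in the first case and to $h$ in the second, and bound the other factor by its supremum. This yields

$$\int_\Sigma f|a|h\,dv\lesssim\frac{g\mathcal A}R,\qquad\int_\Sigma f|\partial_va|h\,dv\lesssim\frac{g\mathcal A}{R^2\phi_0}=R^{-2/3}\,\frac{g\mathcal A}R .$$

Similarly, $k/\phi_0$ and $k^\perp/\phi_0^2$ are $S(\phi_0)$-multipliers of $H^\flat$. The same argument, together with the choice of $\Pi$, gives $\int_\Sigma f|q'\tilde k|h\,dv\lesssim R^{-2/3}g\mathcal F/R$ with $\|\mathcal F\|_2\lesssim1$. Inserting these bounds in (4.9) proves the lemma. ∎

We often split $\mathcal A$ at a frequency $\nu$. By (4.6),

$$\|\mathcal A_{\le\nu}\|_{L^2L^\infty}\lessapprox\nu^s,\qquad\|\mathcal A_{>\nu}\|_2\lessapprox\nu^{-1}.$$

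Taking $\nu=R^2$ and using (4.1), we get

$$\|g\mathcal A\|_2\lessapprox R^{1+2s},\qquad W\lesssim\frac{\mathcal F+|F|\mathcal A}{R\theta'},\qquad\|gW\|_{L^2L^1}\lessapprox\frac{R^{2s}}{\theta'}.\tag{4.10}$$

For $s=0$ there is a better bound. Take $\nu=R^{10}$ and estimate the indicator function in $W$ by $C(\mathcal A_{\le\nu}/(R\theta'))^2+C\mathcal A_{>\nu}$. This gives $W\lesssim W_1+W_2$ with $W_2=|F|\mathcal A_{\le\nu}^2/(R\theta')^2$. Since $\|g\|_{L^\infty L^3}\lesssim R^{5/3}$,

$$\|gW_1\|_{L^2L^1}\lessapprox R^{1/3},\qquad\|gW_2\|_{L^1L^1}\lessapprox\frac R{(R\theta')^2}\lesssim R^{1/3},\qquad\|gW_2\|_{L^1L^{6/5}}\lessapprox\frac{R^{5/3}}{(R\theta')^2}.\tag{4.11}$$

The next lemma refines (3.3).

**Lemma 4.4.** *Let $\psi$ be smooth and supported in $R/2\le|v|\le2R$, and put $\psi_1=(\mathcal D\mathcal T\psi,\ \theta\,\omega\times\partial_x\psi,\ \theta^2\partial_x\psi)$. Then*

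$$\Big|\iiint\chi f\,\mathcal T\psi\Big|\lesssim\iint\Big[\Big(\varrho_\theta+\frac{gW}R+\varrho_\theta\,\frac{\mathfrak b^\perp+\theta\mathfrak b}{R\theta}\Big)\psi^\sharp+\frac{g\mathcal A}R\,\psi_1^\sharp\Big]dx\,dt .$$

*Proof.* Test (VM.1) with $\chi\,\psi(t,x,p)$, which is compactly supported in the interior of $\Sigma$ with respect to $v$. We have

$$\mathcal L[\psi(p)]=(\mathcal T\psi)(p)+(\hat v-\hat p)\cdot(\partial_x\psi)(p)+O\big(|\mathcal L[q(p)]|\,\psi^*\big).$$

Let $d=|q(p)-q(v)|$. The component of $\hat v-\hat p$ orthogonal to $p$ is $O(\theta d)$. The parallel component is $O(\theta^2d^2+R^{-2}d)=O(\theta^2d)$. Thus the sum of the first two terms differs from $(\mathcal T\psi)(v)$ by $O(d\,\psi_1^*)$. The term in which $\mathcal T$ falls on $\chi$ is $O(\psi^*)$. Now use (4.2), (4.7) and (4.8). ∎

## 5 Dispersion of the particles

### 5.1 Close encounters

For $R^{-2/3}\le\theta\le1$ let $\mathcal N=1+\|gW\|_{L^1L^1}+B+B^\perp/\theta$. By Lemma 4.2, (4.10) and (4.11), we have $\mathcal N\lessapprox\mathcal N_R(\theta)$, where we may take

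$$\mathcal N_R(\theta)=R^{1/3+2s}+\frac{R^{4s}}\theta,\qquad\text{or, if }s=0,\qquad\mathcal N_R(\theta)=R^{1/3}+\frac{B^\perp}\theta.\tag{5.1}$$

Note that $B^\perp$ does not depend on $\theta$.

**Lemma 5.1.** *Let $f,f'$ be any two species, $\chi,\chi'$ cutoffs, $t_0\in\mathbb R$, $\ell>0$, and $\min\{R,R'\}^{-2/3}\le\theta\le1$. Let $\mathcal P$ be the integral of $(\chi f)(t,x,v)\,(\chi'f')(t+t_0,x',v')$ over all $(t,x,v,x',v')$ with*

$$\tfrac R2\le|v|\le2R,\qquad\tfrac{R'}2\le|v'|\le2R',\qquad|x-x'|\le\ell,\qquad\theta\le|\omega-\omega'|\le2\theta .$$

*Then, uniformly in $t_0$,*

$$\mathcal P\lessapprox\frac\ell{\theta RR'}\big(\mathcal N_R(\theta)+\mathcal N_{R'}(\theta)\big).$$

*Proof.* Let $p,p'$ be the corrected momenta at the scale $\theta$. Primed quantities are evaluated at time $t+t_0$. Put

$$w=\frac p{|p|}-\frac{p'}{|p'|},\qquad n=\frac w{|w|},\qquad z=x-x',\qquad[z]=(16\ell^2+|z|^2)^{1/2}.$$

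Let $\gamma\ge0$ be smooth, supported in $[1/4,4]$ and equal to $1$ on $[1/3,3]$. Let $\Psi$ be smooth and nondecreasing, with $\Psi'=1$ on $[-1/4,1/4]$ and $\Psi'=0$ outside $[-1/2,1/2]$.

The product $ff'$ solves the Vlasov equation in the doubled variables. This follows from the product rule for tensor products of test functions, and then by density. We test it with

$$\chi\chi'\,\gamma\Big(\frac{|p|}R\Big)\gamma\Big(\frac{|p'|}{R'}\Big)\gamma\Big(\frac{|w|}\theta\Big)\Psi\Big(\frac{z\cdot n}{[z]}\Big).$$

Where $\Psi'\ne0$, the gradient $\partial_z(z\cdot n/[z])$ has norm at most $2/[z]$, and its $n$-component is at least $3/(4[z])$. Also,

$$\hat v-\hat v'=w+O(c_0\theta)+O(\min\{R,R'\}^{-2}).$$

For small $c_0$, the term in which $z$ is differentiated is therefore nonnegative. On the set defining $\mathcal P$ it is $\gtrsim\chi\chi'\theta/\ell$.

All other terms are supported in $|\omega-\omega'|\lesssim\theta$. Those in which $\chi$ or $\chi'$ is differentiated contribute $O(1/(RR'))$. The rest are bounded by $C\chi\chi'(|\mathcal L[q(p)]|+|\mathcal L'[q(p')]|)$. For fixed $v'$, the indicator function of $\{|\omega-\omega'|\lesssim\theta\}$ is $\theta$-dominated by $1$. We apply (4.8) in the unprimed variables and then integrate $\chi'f'$, whose mass on its shell is $O(1/R')$. The first of the two terms thus contributes $\lesssim\mathcal N/(RR')$. The second is symmetric. ∎

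### 5.2 Momentum averages

Put $\theta_*=R^{-3/8}$. For $\lambda\ge2$ and $R^{-1}\le\theta\le1$ let $\Lambda=\lambda\theta$, and consider

$$\mathcal V=\int m(D,v)(\chi f)\,dv,\qquad m=\beta_\lambda(|\xi|)\,\beta_R(|v|)\,\beta_\theta(\vartheta)\,m_0 .$$

Here $m_0$ is $1$, a component of $\hat v$, or a component of $\theta^{-1}\mathbb P(\xi)\hat v$. If $\theta\le\theta_*$, we also allow $\beta_{\le\theta}$ in place of $\beta_\theta$. Plancherel's theorem and Bernstein's inequality give

$$\|\mathcal V\|_2^2\lesssim\min\{R^2\theta^2,\ \lambda^3\theta^2R^{-2}\},\qquad\text{hence}\qquad\lambda^{-1}\|\mathcal V\|_2^2\lesssim\min\{\Lambda^2R^{-2},\ R^{2/3}\theta^2\}.\tag{5.2}$$

**Lemma 5.2.** *Let $\theta>\theta_*$ and $\theta_1\ge R^{-2/3}$. Then*

$$\lambda^{-1}\|\mathcal V\|_2^2\lessapprox\frac{R^2\theta_1^2}\Lambda+\frac{\Lambda\,\mathcal N_R(\theta_1)}{R^2\theta_1}.\tag{5.3}$$

*If $\theta_1\ge\theta$, the second term may be omitted. If $\theta_1\ge\theta_*$ and $\lambda\ge R^{13/10+2s}$, the first term may be replaced by $R^{2+2s}\theta_1\theta_*/\Lambda$.*

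*Proof.* It suffices to treat $\theta_1\le\theta$. Let $(\gamma_\kappa(\omega))_\kappa$ be a smooth partition of unity adapted to caps of size $\theta_1$. Inserting it gives $\mathcal V=\sum_\kappa\mathcal V_\kappa$. If $\theta_1=\theta$, the Fourier supports of the $\mathcal V_\kappa$ have bounded overlap, so $\|\mathcal V\|_2^2\lesssim\sum\|\mathcal V_\kappa\|_2^2$.

*Step 1: Distant caps.* In general, expand the square. Pairs of caps at distance less than $\theta_1$ contribute $\lesssim\sum\|\mathcal V_\kappa\|_2^2$. By the Cauchy–Schwarz inequality in $v$, this is $\lesssim R^2\theta_1^2$.

The symbol $m(\xi,v)m(\xi,v')$ is smooth in $\xi$ at the scale $\Lambda$, and its support has measure $\lesssim\lambda^3\theta^2$. Its kernel is thus $O\big(\lambda^3\theta^2(1+\Lambda|x-x'|)^{-10}\big)$. Apply Lemma 5.1 with $\ell=2^i/\Lambda$, $i\ge0$, and with the dyadic angles above $\theta_1$. The remaining pairs then contribute

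$$\lessapprox\lambda^3\theta^2\,\frac{\mathcal N_R(\theta_1)}{\Lambda R^2\theta_1}=\lambda\,\frac{\Lambda\,\mathcal N_R(\theta_1)}{R^2\theta_1}.$$

This proves (5.3).

*Step 2: Averaging within a cap.* Let $\Gamma^2=\theta_1\theta_*/\theta$. For the last claim we must show $(\sum\|\mathcal V_\kappa\|_2^2)^{1/2}\lessapprox R^{1+s}\Gamma$. By duality we estimate $\iiint\chi f\,\Theta$, where

$$\Theta=\sum_\kappa\gamma_\kappa\,m(D,v)G_\kappa,\qquad\sum_\kappa\|G_\kappa\|_2^2\le1 .$$

Write $\Theta=\beta(\sigma/(\lambda\theta_*))\Theta+\mathcal T\psi$.

Fix $(\tau,\xi)$ and use polar coordinates about $\xi$. On the support of $\gamma_\kappa m$ the azimuth ranges over a set of length $\lesssim\theta_1/\theta$. For fixed $|v|$, the symbol $\sigma$ is affine in the cosine of the polar angle, with slope $\sim\lambda$. Hence

$$\int_{\operatorname{supp}\gamma_\kappa m}\big\langle\sigma/(\lambda\theta_*)\big\rangle^{-2}dv\lesssim R^3\Gamma^2.\tag{5.4}$$

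Since $\chi f1_\Sigma$ has $L^2$-norm $\lesssim R^{-1/2}$, the first part of $\Theta$ contributes $\lesssim R\Gamma$.

To the second part we apply Lemma 4.4 at the scale $\theta_*$. At this scale the $\mathcal D$-derivatives of $\gamma_\kappa m$ are bounded, and those of $\sigma$ are $O(\lambda\theta_*)$. The symbols of $\psi_1$ are therefore bounded, with their derivatives, and supported in caps of size $\theta_1$. Using (5.4) for $\psi$, we get

$$\|\psi^\sharp\|_2+\lambda^{-3/2}\|\psi^\sharp\|_{L^2L^\infty}\lesssim\frac\Gamma{\lambda\theta_*^2},\qquad\|\psi_1^\sharp\|_2\lesssim\frac{\theta_1}{\theta_*}\le\Gamma\theta_*^{-3/2}.$$

By (4.10), the term with $\psi_1$ is $\lessapprox R\Gamma\cdot R^{2s-7/16}\le R^{1+s}\Gamma$.

Next, $gW\lesssim R^{19/8}(\mathcal F+|F|\mathcal A)$ by (4.10). Split $\mathcal A$ at $\nu=\lambda^{3/2}$. On $\operatorname{supp}\chi$ we have $\||F|\mathcal A_{\le\nu}\|_2\lessapprox\lambda^{3s/2}$ and $\||F|\mathcal A_{>\nu}\|_{L^2L^1}\lessapprox\lambda^{-3/2}$. Furthermore, $\|\varrho_{\theta_*}\|_2\lesssim R$ and

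$$\|g\mathfrak b\|_2\lessapprox\sum_\mu\min\{R\mu^{1+s},R^3\mu^{s-1/2}\}\lessapprox R^{7/3+4s/3}\le R^{19/8}\lambda^{3s/2}.$$

So the terms with $\psi^\sharp$ are

$$\lessapprox R^{11/8}\lambda^{3s/2}\,\frac\Gamma{\lambda\theta_*^2}=R\Gamma\cdot R^{9/8}\lambda^{3s/2-1}.$$

This is at most $R^{1+s}\Gamma$, because $\frac98-s\le(\frac{13}{10}+2s)(1-\frac{3s}2)$ for $0\le s\le\frac38$. ∎

**Proposition 5.3.** *We have $\lambda^{-1/2}\|\mathcal V\|_2\lessapprox R^s$ and $M(\lambda,R)\lessapprox R^s$. If $s=0$, then also*

$$\|\chi\rho_R\|_2\lessapprox R^{13/16}.\tag{5.5}$$

*Proof.* We distinguish three cases.

*Case 1: $\theta\le\theta_*$ or $\Lambda\le R^{9/10}$.* Then (5.2) gives $\lambda^{-1}\|\mathcal V\|_2^2\lesssim R^{-1/12}$.

*Case 2: $\theta>\theta_*$ and $\Lambda\ge R^{13/10+2s}$.* Take $\theta_1=\Lambda R^{-5/3+1/40}\ge\theta_*$ and use the improved form of (5.3). This gives

$$\lambda^{-1}\|\mathcal V\|_2^2\lessapprox R^{2s-1/60}+R^{2s-1/40}+\frac{R^{4s+4/3-1/20}}\Lambda\lesssim R^{2s-1/60}.$$

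*Case 3: $\theta>\theta_*$ and $R^{9/10}<\Lambda<R^{13/10+2s}$.* Take $\theta_1=\Lambda^{1/2}R^{s-1}\ge R^{-11/20}$. Then (5.3) gives

$$\lambda^{-1}\|\mathcal V\|_2^2\lessapprox R^{2s}+\Lambda^{1/2}R^{s-2/3}\lesssim R^{2s}.$$

Summing over $\theta_*\le\theta\le1$ bounds $M$.

Now let $s=0$. By (H$_0$), the frequencies $\lambda\le R^{13/10}$ contribute $\lessapprox R^{13/20}$ to (5.5). By Lemma 3.2, those above $R^{24}$ contribute $O(1)$. For the frequencies in between, $\|\mathcal V\|_2^2\lessapprox R^2\theta_*=R^{13/8}$. This follows from Lemma 5.2 with $\theta_1=\theta$ if $\theta>\theta_*$, and from (5.2) otherwise. ∎

### 5.3 A cancellation

For $s=0$, only Case 3 fails to gain a power of $R$. The gain comes from the fact that the electric and magnetic forces between fast particles with parallel velocities almost cancel.

**Lemma 5.4.** *If (H$_0$) holds, then $B^\perp\lesssim R^{-c}$.*

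*Proof.* By Lemma 4.2 and (4.1), the frequencies $\mu\le R^{1/2}$ and $\mu\ge R^3$ contribute $\lessapprox R^{-1/2}$. Fix one of the $O(\log R)$ other frequencies. Let $\eta=R^{-\delta}$ and $\eta_1=R^{-\delta_1}$ with small $\delta,\delta_1>0$.

*Step 1: Waves nearly parallel to $v$.* In (4.5) decompose $U_\mu$ by means of $\beta_{\le\eta}(\vartheta)$ and $\beta_\phi(\vartheta)$, $\phi>\eta$. In the terms with angle at most $\eta$, taking the $\perp$-part gains a factor $\eta$ by (4.3). As in the proof of Lemma 4.2, they contribute $\lessapprox\eta$ to $B^\perp$. The term $b_\mu^0$ contributes $\lessapprox\mu^{-1/2}$. It remains to treat

$$\tilde b=\sum_{\eta<\phi\le1}\beta_\phi(\vartheta)\,\partial_x\big[(1-Q_{\mu,\phi})(\hat v\cdot A_\mu-U_\mu)-Q_{\mu,\phi}U_\mu\big].$$

*Step 2: The cancellation.* Put $J=\hat v\rho^\flat-j^\flat$. On the Fourier side, the continuity equation reads $\sigma\rho^\flat=\xi\cdot J$. Omitting the factor $\beta_\mu(|\xi|)$, we obtain there

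$$U_\mu=\frac{\xi\cdot J}{\sigma|\xi|^2},\qquad\hat v\cdot A_\mu-U_\mu=\frac{-\hat v\cdot J+\tau|\xi|^{-2}\xi\cdot J-(1-|\hat v|^2)\rho^\flat}{|\xi|^2-\tau^2}.$$

Use the first formula on the support of $Q_{\mu,\phi}$, where (4.4) holds, and the second on the support of $1-Q_{\mu,\phi}$.

After rescaling $(\tau,\xi)$ by $\mu$, this expresses $\mu\tilde b$ by smooth multipliers of $J$ and $R^{-2}\rho^\flat$. They are supported in $|\xi|\sim1$. Uniformly in $v$, their derivatives $\partial_\tau^i\partial_\xi^l$ are $O(\eta^{-C}\langle\tau\rangle^{-1-i})$ with $C=C(i,l)$. A dyadic decomposition in $\tau$ shows that the unscaled kernels are bounded by $\eta^{-C}k_\mu(t)\Phi_\mu(x)$, where $k_\mu(t)=C\mu|\mu t|^{-1/2}\langle\mu t\rangle^{-2}$ is bounded in $L^1$. Moreover,

$$|J|+R^{-2}|\rho^\flat|\lesssim\sum_{\text{species}}\chi_1\int\big(|\hat v-\hat v'|+R^{-2}\big)f'\,dv'+(\text{a fixed function in }L^2).$$

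By (3.7), the $L^2$-function contributes $\lessapprox\eta^{-C}\mu^{-1/2}$. The contribution of the rest is bounded by $\eta^{-C}\sup_{t_0}\sum_{f',R'}Y_{R'}$, where

$$Y_{R'}=\frac1\mu\int\Phi_\mu(x-x')\big(|\hat v-\hat v'|+R^{-2}\big)\,(\chi f1_\Sigma)(t,x,v)\,(\chi_1\beta_{R'}f')(t+t_0,x',v')$$

and the integral is over $(t,x,v,x',v')$.

*Step 3: Estimate of $Y_{R'}$.* For $R'\ge\mu^2$, the mass bounds give $Y_{R'}\lesssim\mu^2/(RR')$. For $R'\le\mu^{1/4}$, (3.1) and (3.7) give $Y_{R'}\lessapprox R'\mu^{-1/2}$. These two ranges sum to $\lessapprox R^{-1/8}$. For the other $O(\log R)$ values we have $R_-:=\min\{R,R'\}\ge R^{1/8}$.

On the set $|\omega-\omega'|\le\eta_1$ the weight in $Y_{R'}$ is $O(\eta_1)$. Since $\Phi_\mu\lesssim\Phi_\mu*\Phi_\mu$, the Cauchy–Schwarz inequality and (3.7) bound this part by $\lessapprox\eta_1$.

For the complementary part there are two bounds. Lemma 5.1, with $\ell=2^i/\mu$ and the first choice in (5.1), gives $\mu\eta_1^{-2}R_-^{-5/3}$. The Cauchy–Schwarz inequality, with (5.5) for the smaller momentum and (3.7) for the larger, gives $\mu^{-1/2}R_-^{13/16}$. Their geometric mean with weights $1/3$ and $2/3$ is $\eta_1^{-2/3}R_-^{-1/72}$. Altogether,

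$$B^\perp\lessapprox\eta+\eta^{-C}\big(R^{-1/8}+\eta_1+\eta_1^{-2/3}R^{-1/576}\big).$$

Choose $\delta_1=1/1000$ and then $\delta$ small. ∎

**Proposition 5.5.** *If (H$_0$) holds, then $\lambda^{-1/2}\|\mathcal V\|_2\lessapprox R^{-c}$. Consequently,*

$$M(\lambda,R)\lesssim(\lambda R)^{-c}\quad\text{for all }\lambda,R,\qquad\|\mathfrak b_\mu^\perp\|_2\lessapprox\mu^{-1/2-c}.\tag{5.6}$$

*Proof.* In Case 3 above, take $\theta_1=\Lambda^{1/2}R^{-1-\delta}$ and use the second choice in (5.1). Then (5.3) is $\lessapprox R^{-2\delta}+R^{\delta-1/60}+R^{2\delta}B^\perp$, which is a negative power of $R$ for small $\delta$. This bounds $M$ in the range (3.4), and Lemma 3.2 covers the other pairs. Summing over the momenta and using Lemma 4.2 gives the last claim. ∎

## 6 The transversal current

**Proposition 6.1.** *Assume (H$_s$) and (3.4), and let $\bar s=\max\{s,\ 3s/2-1/6\}$. Then*

$$I(\lambda,R)\lessapprox R^{\bar s}+\lambda^{s/(1+s)}.$$

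*If $s=0$, then $I(\lambda,R)\lesssim R^{-c}$.*

*Proof.* Let $\|G\|_{X^{1/2}}\le1$. We have to estimate $\iiint\chi f\beta_R\,\hat v\cdot\mathbb PP_\lambda G$. Decompose it by means of $\beta_{\le\theta_0}(\vartheta)$ and $\beta_\theta(\vartheta)$, $\theta_0<\theta\le1$, where $\theta_0\ge R^{-2/3}$ is chosen below.

Since $|\mathbb P(\xi)\hat v|\le\vartheta$, the lowest piece is $\lesssim R\theta_0^2$ by (5.2). In the piece with angle $\theta$, split $G$ by means of $Q_{\lambda,\theta}$. We have $\|(1-Q_{\lambda,\theta})G\|_2\lesssim(\lambda\theta^2)^{-1/2}$. This part therefore contributes

$$\lesssim\theta\|\mathcal V\|_2\,(\lambda\theta^2)^{-1/2}=\lambda^{-1/2}\|\mathcal V\|_2,$$

which Propositions 5.3 and 5.5 bound as required.

The other part is $N_\theta=|\iiint\chi f\,\mathcal T\psi|$ with

$$\psi=\mathcal T^{-1}\beta_R\,\beta_\theta(\vartheta)\,Q_{\lambda,\theta}\,\hat v\cdot\mathbb PP_\lambda G .$$

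By (4.3) and (4.4), the symbol of $\psi$ lies in $(\lambda\theta)^{-1}S(\theta)$, and that of $\psi_1$ lies in $\theta S(\theta)$. Lemma 4.1 gives

$$\|\psi^\sharp\|_{L^2L^\infty}\lessapprox\theta^{-1},\qquad\|\psi^\sharp\|_{L^\infty L^6}\lessapprox\theta^{-1/3},\qquad\|\psi_1^\sharp\|_2\lesssim\theta,\qquad\|\psi_1^\sharp\|_{L^2L^\infty}\lessapprox\lambda\theta .$$

We apply Lemma 4.4. By (4.1) and Lemma 4.2,

$$\|\varrho_\theta\mathfrak b\|_{L^2L^1}\lessapprox\sum_\mu\min\{\mu^{1+s}/R,\ R\theta\mu^{s-1/2}\}\lessapprox(R^2\theta)^{2(1+s)/3}.\tag{6.1}$$

In the term with $\psi_1$, split $\mathcal A$ at $\nu=\lambda^{1/(1+s)}$. That term is then $\lessapprox\theta(\nu^s+\lambda/\nu)$. Together with (4.10) we obtain

$$N_\theta\lessapprox\frac1{R\theta}+\frac{R^{2s}}{R\theta\theta'}+\frac{(R^2\theta)^{2(1+s)/3}}{(R\theta)^2}+\theta\lambda^{s/(1+s)}.\tag{6.2}$$

Take $\theta_0=R^{(s-1)/2}$, so that $R\theta_0^2=R^s$. For $\theta\ge\theta_0$, the second term is $\lesssim R^s+R^{3s/2-1/6}$ and the third is $\lesssim R^{s(1+s)/3}$. This proves the first claim.

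Now let $s=0$, and take $\theta_0=R^{-1/2-\delta}$ instead. The lowest piece is $\lesssim R^{-2\delta}$.

*Case 1: $\theta\ge R^{-1/16}$.* We use (3.3) directly. By (5.5), applied with a larger cutoff, $\|\varrho\|_2\lessapprox R^{13/16}$. Hence

$$N_\theta\lesssim\iint\varrho\Big(1+\frac{|F|}{R\theta}\Big)\psi^\sharp\lessapprox\frac{R^{13/16}}{R\theta^2}\le R^{-1/16}.$$

*Case 2: $\theta_0<\theta<R^{-1/16}$.* The first and last terms of (6.2) are $\lesssim R^{-1/16}$. By (4.11), the second can be replaced by

$$\frac{R^{-2/3}}\theta+\frac{R^{2/3}\theta^{-1/3}}{(R\theta')^2}\lesssim R^{-1/6+7\delta/3}.$$

By (5.6), the estimate (6.1) holds for $\mathfrak b^\perp$ with $-c$ in place of $s$. In Lemma 4.4 the function $\mathfrak b$ itself carries an additional factor $\theta$. So the third term can be replaced by

$$R^{-2/3}\theta^{-4/3}\big((R^2\theta)^{-2c/3}+\theta\big)\lesssim R^{4\delta/3}\big(R^{-2c/3}+R^{-1/16}\big).$$

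A small $\delta$ proves the second claim. ∎

*Proof of Theorem 3.1.* Assume (H$_s$). In the range (3.4), Lemma 3.2 and Propositions 5.3 and 6.1 give

$$M+I\lessapprox\min\{\lambda/R,\ R^{\bar s}\}+\lambda^{s/(1+s)}\lesssim\lambda^{\bar s/(1+\bar s)}.$$

This range contains $O(\log\lambda)$ values of $R$. By Lemma 3.2, the sum over all other $R$ is bounded. Thus (H$_s$) implies (H$_{\bar s/(1+\bar s)}$).

Starting from $s=3/8$ we reach $s=19/67<1/3$. From then on $\bar s=s$, and the iterates of $s\mapsto s/(1+s)$ tend to zero. The hypothesis allows an arbitrarily small loss in the exponent, so (H$_0$) follows, each $\iota$ requiring only finitely many steps. Lemma 3.2 and Propositions 5.5 and 6.1 now give the theorem. ∎

## 7 Conservation of energy

*Proof of Theorem 2.3.* Every test function is a linear combination of squares of cutoffs, so we may take $\varphi=\chi^2$. Put

$$\mathcal W_{\lambda,R}=\sum_\alpha e_\alpha\int_{t_1}^{t_2}\!\!\int\chi E\cdot P_\lambda(\chi j^\alpha_R)\,dx\,dt .$$

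*Step 1: The double series converges absolutely.* By (3.7) with $s=0$ and $\chi_1=\chi$,

$$\|(1-\mathbb P)P_\mu(\chi E)\|_2\lessapprox\mu^{-1/2},\qquad\|\mathbb PP_\mu(\chi E)\|_{X^{1/2}}\lessapprox1 .$$

The longitudinal part of $\mathcal W_{\lambda,R}$ is therefore $\lessapprox M(\lambda,R)$.

For $0<\delta<1/2$, multiplication by $1_{[t_1,t_2]}$ is bounded on $H^{1/2-\delta}(\mathbb R)$. Hence it is bounded on $X^{1/2-\delta}$, which is the sum of the two spaces $e^{\pm it|D_x|}H^{1/2-\delta}_tL^2_x$. By interpolation with (3.1), the transversal part is

$$\lessapprox\|\mathbb PP_\lambda(\chi j_R)\|_{X^{-1/2+\delta}}\lesssim I(\lambda,R)^{1-2\delta}R^{2\delta}.$$

For small $\delta$, Theorem 3.1 gives $|\mathcal W_{\lambda,R}|\lesssim(\lambda R)^{-c}$.

*Step 2: The field.* Let $S_\nu=\beta_{\le\nu}(|D_x|)$. By (VM.2), $S_\nu^{1/2}(\chi F)\in H^1_tL^2_x$, so we may differentiate $\frac12\int\chi F\cdot S_\nu(\chi F)\,dx$ in time. The curl terms cancel, up to derivatives of $\chi$. As $\nu\to\infty$, all terms not containing $j$ converge because their factors lie in $L^2$. We get

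$$\Big[\int\tfrac12\varphi|F|^2dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(\tfrac12|F|^2\partial_t\varphi+(E\times H)\cdot\partial_x\varphi-\varphi E\cdot u\big)\,dx\,dt-\sum_\lambda\sum_R\mathcal W_{\lambda,R}.$$

*Step 3: The particles.* In (2.2) choose the radial function $w$ with $w(0)=m_\alpha$ and $\partial_vw=\beta_{\le R}(|v|)\hat v_\alpha$. It increases to $v^0_\alpha$ as $R\to\infty$. By dominated convergence,

$$\Big[\sum_\alpha\iint\varphi v^0_\alpha f^\alpha\Big]_{t_1}^{t_2}=\sum_\alpha\int_{t_1}^{t_2}\!\!\iint\big(v^0_\alpha\partial_t\varphi+v\cdot\partial_x\varphi\big)f^\alpha+\sum_R\sum_\lambda\mathcal W_{\lambda,R}.$$

By Step 1 the two iterated sums agree. Adding the identities proves the theorem. ∎

*Proof of Theorem 2.4.* Let $\Omega$ be a ball. For $u=0$ the system is invariant under $(t,v,H)\mapsto(-t,-v,-H)$. Proposition 2.2 thus continues the solution in $\Omega$ to $-1<t<0$, with $u=0$ there. The constraints (VM.3) persist, so we obtain a local weak solution on $]-1,T[\times\Omega$. Theorem 2.3 therefore applies with $t_1=0$.

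Since $\Omega$ is arbitrary, we may choose $\varphi=\beta(|x|/n)$ on $[0,t]$. As $|\mathfrak s|\le\mathfrak e\in L^\infty L^1$, the flux term vanishes for $n\to\infty$. This gives the energy balance.

The kinetic energy and the field energy are lower semicontinuous in time, and their sum is continuous. Hence both are continuous. Together with weak continuity this gives $F\in C([0,T[;L^2)$. ∎

## 8 Uniqueness

*Proof of Theorem 2.5.* The auxiliary notation of Sections 4–6 is no longer used. Let $((\bar f^\alpha),\bar F)$ be the solution with Lipschitz field, and let $((f^\alpha),F)$ be any weak solution with the same data. We work on $[0,T']$ with $T'<T$, and norms are now taken in $x$ only. Put

$$G=F-\bar F,\qquad Y(t)=\int_0^t\|G\|_{L^2}^2\,dt' .$$

*Step 1: Trajectories.* We use the superposition principle [AC, Theorem 3.4]. It states that a solution $(\mu_t)$ of a continuity equation in finite nonnegative measures, whose vector field $\mathbf b$ satisfies $\iint|\mathbf b|/(1+|z|)\,d\mu_t\,dt<\infty$, is the family of time marginals of a measure on integral curves of $\mathbf b$. The integrability holds here by (2.1).

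Let $\eta^\alpha$ be such a measure for $f^\alpha$, with curves $Z=(X,V)$. Since $|\dot X|<1$, both solutions are supported in a fixed ball in $x$. Let $\bar Z=(\bar X,\bar V)$ be the characteristic of $\bar F$ starting at $Z(0)$. It is unique, so its distribution at time $t$ is $\bar f^\alpha(t)$. Choose $P$ with $|\bar V|\le P-1$, and let

$$d(t)=\min\Big\{1,\ \sup_{t'\le t}|Z(t')-\bar Z(t')|\Big\}.$$

As long as $d<1$ we have $|V|\le P$. Gronwall's inequality gives $d(t)\lesssim\int_0^t|G(t',X)|1_{\{|V|\le P\}}\,dt'$. Since $f^\alpha$ is bounded,

$$\iint_{|v|>P}f^\alpha(t)\,dv\,dx\le\int d(t)^2\,d\eta^\alpha\lesssim Y(t).\tag{8.1}$$

For $\psi\in C_c^\infty(\mathbb R^6)$, let $h$ be the sum of $|\psi|$ and the Hardy–Littlewood maximal function of $|\nabla\psi|$. Then

$$|\psi(z)-\psi(\bar z)|\lesssim\min\{1,|z-\bar z|\}\,\big(h(z)+h(\bar z)\big).$$

Both $Z(t)$ and $\bar Z(t)$ have bounded densities, and $\|h\|_{L^2}\lesssim\|\psi\|_{H^1}$. Hence

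$$\|f^\alpha(t)-\bar f^\alpha(t)\|_{H^{-1}(\mathbb R^6)}^2\lesssim Y(t).\tag{8.2}$$

*Step 2: The field of the slow particles.* Let $\zeta(v)=\beta(|v|/P)$, and split $j=j_{\rm lo}+j_{\rm hi}$ by means of $\zeta$ and $1-\zeta$. Write $\mathcal M(E,H)=(\operatorname{curl}H,-\operatorname{curl}E)$. Let $G_1$ solve

$$(\partial_t-\mathcal M)G_1=(\bar j-j_{\rm lo},0),\qquad G_1(0)=0 .$$

We claim that

$$\|G_1(t)\|_{L^2}^2+\int_0^t\|G_1\|_{L^4}^4\,dt'\lesssim Y(t).\tag{8.3}$$

By linearity it suffices to consider the contribution of one species. The field of a uniformly moving charge has the symbol

$$\mathcal C_v(\xi)=\frac{i\big((\xi\cdot\hat v)\hat v-\xi,\ \xi\times\hat v\big)}{|\xi|^2-(\xi\cdot\hat v)^2}.$$

For $v\in\operatorname{supp}\zeta$ it is smooth for $\xi\ne0$ and homogeneous of degree $-1$. It satisfies $(\hat v\cdot\partial_x+\mathcal M)\mathcal C_v(D)=(\hat v,0)$. Put $C=\int\zeta\,\mathcal C_v(D)(f-\bar f)\,dv$. The two Vlasov equations give

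$$G_1(t)=C(t)-\int_0^te^{(t-t')\mathcal M}(S_1+S_2)\,dt',$$

where

$$S_1=\int\partial_v(\zeta\mathcal C_v)(D)\cdot\big[(K-\bar K)f\big]\,dv,\qquad S_2=\int\partial_v(\zeta\mathcal C_v)(D)\cdot\big[\bar K(f-\bar f)\big]\,dv .$$

These multipliers have kernels $O(|x|^{-2})$. They map $L^2$ to $H^1_{\rm loc}$, and compactly supported $L^2$-functions to $H^1$. Using duality, (8.2) and the Lipschitz bound for $\bar K$, we find

$$\|C\|_{L^2}+\|S_2\|_{L^2}\lesssim Y^{1/2}.$$

Boundedness of $f$ and $\bar f$ gives

$$\|C\|_{L^\infty}+\|S_2\|_{L^\infty}+\|S_2\|_{H^1}\lesssim1,\qquad\|S_1\|_{H^1}\lesssim\|G\|_{L^2}.$$

The $L^2$-part of (8.3) follows. By interpolation,

$$\|C\|_{L^4}+\|S_2\|_{L^4}+\|S_2\|_{H^{1/2}}\lesssim Y^{1/4}.$$

The group $e^{t\mathcal M}$ fixes gradient fields, and $\mathbb P$ is bounded on $L^4$. On divergence free fields the group maps $H^{1/2}$ to $L^4L^4$ by Strichartz' estimate [GV]. This handles $C$ and $S_2$. For $S_1$ use $H^1\subset L^4$ and $Y^2\lesssim Y$. Thus (8.3) holds.

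*Step 3: The energy of the rest.* The field $F_1=(E_1,H_1)=\bar F+G_1$ solves (VM.2) with the current $j_{\rm lo}+u\in L^2L^2$ and the data $\mathring F$. We have $E_1\in L^4_{\rm loc}$ in space-time, while $j_{\rm hi}\in L^\infty L^{4/3}$ has compact support. Mollification in $x$ therefore justifies

$$\frac d{dt}\frac12\|F_1\|_{L^2}^2=-\int E_1\cdot(j_{\rm lo}+u),\qquad\frac d{dt}\int F\cdot F_1=-\int E_1\cdot(j+u)-\int E\cdot(j_{\rm lo}+u).$$

Let $w_\alpha$ be radial with $w_\alpha(0)=0$ and $\partial_vw_\alpha=(1-\zeta)\hat v_\alpha$. By (2.2),

$$\frac d{dt}\sum_\alpha\iint(v^0_\alpha-w_\alpha)f^\alpha=\int E\cdot j_{\rm lo}.$$

We combine these three identities with the energy balance of Theorem 2.4. Since $w_\alpha\mathring f^\alpha=0$, the result is

$$\frac12\|(G-G_1)(t)\|_{L^2}^2+\sum_\alpha\iint w_\alpha f^\alpha(t)=\int_0^t\!\!\int E_1\cdot j_{\rm hi}\,dx\,dt'.\tag{8.4}$$

Let $\mathcal E=\sum_\alpha\iint_{|v|>P}v^0_\alpha f^\alpha$. Applying (2.1) to $1_{\{|v|>P\}}f^\alpha$ gives $\|j_{\rm hi}\|_{L^1}+\|j_{\rm hi}\|_{L^{4/3}}^{4/3}\lesssim\mathcal E$. The field $\bar E$ is bounded on the support of $j_{\rm hi}$. By Young's inequality, the right-hand side of (8.4) is thus $\lesssim\int_0^t(\mathcal E+\|G_1\|_{L^4}^4)\,dt'$.

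Since $v^0_\alpha\lesssim1+w_\alpha$, the estimates (8.1), (8.3) and (8.4) give

$$\|G(t)\|_{L^2}^2+\mathcal E(t)\lesssim\int_0^t\big(\|G\|_{L^2}^2+\mathcal E\big)\,dt' .$$

Hence $G=0$, and then $f^\alpha=\bar f^\alpha$ by (8.2). ∎

## 9 Some final remarks

On the whole space, Theorem 2.4 gives

$$\Big(\int\mathfrak e(t)\,dx\Big)^{1/2}\le\Big(\int\mathfrak e(0)\,dx\Big)^{1/2}+\frac1{\sqrt2}\int_0^t\|u\|_{L^2}\,dt'$$

for every weak solution. An energy constraint of the kind imposed in [We1] is therefore redundant in this class. For compactly supported initial densities, Theorem 2.5 shows that the control determines the state whenever it admits one state with a Lipschitz field.

Theorem 2.3 is local, so it also applies on a torus and in the interior of a container, provided the energy is locally bounded in $L^\infty L^1$. The boundary condition for the particles, and the permittivity and permeability outside the container, play no role there. We do not prove an energy balance across the wall, nor do we claim uniqueness when no solution has a Lipschitz field.
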